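# The theorems of Hochster–Roberts and Boutot in positive characteristic

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $G$ be a reductive group over an algebraically closed field $K$ of characteristic $p>0$, let $V$ be a $G$-module, and put $R=K[V]^G$. The Cohen–Macaulay defect of $R$ can be arbitrarily large. We show that the Hochster–Roberts theorem nevertheless holds after passing to Witt vectors and inverting $p$:

*For every homogeneous system of parameters $f_1,\dots,f_d$ of $R$, the Teichmüller lifts $[f_1],\dots,[f_d]$ form a regular sequence in $W(R_{\rm perf})[1/p]$.*

We deduce this from the corresponding form of Boutot's theorem:

*If an affine $G$-variety $X$ has $W\mathcal O$-rational singularities, for example if it is smooth, then so has $X/\!/G$.*

There is no condition on $p$, on $G$ or on the action. The proof rests on a characterization of reductive groups: for $i>0$ and every finitely generated $G$-algebra $A$, the exponent of $H^i(G,W_nA)$ is bounded independently of $n$.

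## Introduction

In characteristic $0$, two theorems govern the singularities of invariant rings of a reductive group $G$. By Hochster and Roberts [HR], $K[V]^G$ is Cohen–Macaulay. By Boutot [Bo], rational singularities pass from an affine $G$-variety $X$ to $X/\!/G$. Both depend on the Reynolds operator.

In characteristic $p$, Kemper [Ke] showed that every reductive group which is not linearly reductive has an invariant ring that is not Cohen–Macaulay. Kohls [Ko] showed that for every such group the Cohen–Macaulay defect is unbounded. Watanabe [Wa] showed that $F$-rationality does not descend even for a torus. The positive results need further hypotheses, the best known being Hashimoto's [Ha] that $G$ is connected and $K[V]$ has a good filtration. This leaves the question of what remains of the two theorems for an arbitrary action of an arbitrary reductive group.

Our answer uses the ring $W(\cdot)$ of Witt vectors. Singularities that are rational with respect to Witt vectors were introduced by Blickle and Esnault [BE]. We use the version of Chatzistamatiou and Rülling [CR], called $W\mathcal O$-rational. We write $R_{\rm perf}=\varinjlim_{x\mapsto x^p}R$. The result is the following (Main Theorem 3.4).

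> Let $G$ be reductive, let $X$ be an affine $G$-variety with $W\mathcal O$-rational singularities, and put $R=K[X]^G$. Then $\operatorname{Spec}R$ has $W\mathcal O$-rational singularities. Moreover, there is a power $p^N$ such that in $W(R_{\rm perf})$
> $$p^N\Big(\big([f_1],\dots,[f_{k-1}]\big):[f_k]\Big)\subseteq\big([f_1],\dots,[f_{k-1}]\big)$$
> whenever $f_1,\dots,f_k\in R$ generate an ideal of height $k$.

For finite groups acting on smooth varieties, the first statement is a main result of [CR], and the second is contained in Baudin [Ba]. The proofs use the trace of the finite map $X\to X/G$. For infinite groups there is no such trace, and the usual geometric substitutes, Luna's slices and Kirwan's desingularization, are not available in characteristic $p$.

We replace the Reynolds operator by the following result (Theorem 2.6).

> A linear algebraic group $G$ is reductive if and only if, for every finitely generated $G$-algebra $A$ and every $i>0$, a single power of $p$ annihilates all the groups $H^i(G,W_nA)$, $n\ge1$.

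Linear reductivity is equivalent to the vanishing of $H^1$, and the counterexamples of Kemper and Kohls are built from nonzero classes in $H^1(G,K[V])$. The theorem says that with Witt vector coefficients such obstructions are torsion of bounded order.

### Structure of the paper

**Section 1** collects the results we quote and proves some permanence properties of $W\mathcal O$-rationality. The descent criterion there is modelled on those of Kollár and Kovács [Kv]. The step from rationality to the Cohen–Macaulay property is due to Baudin [Ba].

**Section 2** proves the characterization of reductive groups. Its main input is the finite generation of cohomology, due to Touzé and van der Kallen [TvdK]. The idea of replacing an ideal by a high power comes from Berthelot, Bloch and Esnault [BBE].

**Section 3** contains the main theorem. We construct a projective morphism $Z\to X/\!/G$, where $Z$ is a quotient with finite stabilizers and has the same Witt vector cohomology as $X/\!/G$ in low degrees, up to bounded torsion. The construction combines Totaro's approximation of classifying spaces [To] with a slicing argument in the style of Kresch and Vistoli [KV].

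**Section 4** applies the results to the examples of [Ko], to projective quotients and to their rational points. It also describes the limits of the theorem.

## 1 Foundations

**Standing assumption.** $K$ is algebraically closed of characteristic $p>0$. A *variety* is an integral quasi-projective $K$-scheme. Linear algebraic groups are smooth, and reductive groups need not be connected. A *$G$-algebra* is a finitely generated commutative $K$-algebra with a rational action of $G$.

### 1.1 Reductive groups

**Theorem 1.1.** *Let $G$ be reductive.*

(a) [TvdK] *For every $G$-algebra $A$, the algebra $H^*(G,A)$ is finitely generated. In particular, each $H^i(G,A)$ is a finite module over the finitely generated algebra $A^G$.*

(b) [Ri], [Ja, I.4.6, I.5.13] *A closed subgroup $H$ is reductive if and only if $G/H$ is affine. In that case, restriction and evaluation at $1$ give $H^i(G,(K[G]\otimes M)^H)\cong H^i(H,M)$ for every $H$-module $M$.*

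(c) [Ja, II.4.11] *If $G$ is connected, then $H^i(G,K)=0$ for $i>0$.*

### 1.2 Witt vectors

For a commutative $\mathbb F_p$-algebra $B$, not necessarily unital, $W_n(B)$ denotes the Witt vectors of length $n$. We put $W(B)=\varprojlim W_n(B)$ and $[b]=(b,0,0,\dots)$. The Frobenius endomorphism of $B$ induces an endomorphism $F$ of $W_n(B)$. We also use the multiplicative groups
$$\Lambda_m(B)=1+TB[T]/(T^{m+1}).$$
The following facts are standard; see [He, §1].

1. Functorially in $B$, the group $\Lambda_m(B)$ is a finite product of groups $W_n(B)$. Every $n$ occurs for some $m$.
2. Both $W_n(B)$ and $\Lambda_m(B)$ have finite functorial filtrations with quotients $(B,+)$. For $\Lambda_m$ this is the $T$-adic filtration. Hence both functors preserve short exact sequences $0\to I\to B\to B/I\to0$.
3. We have $(1+\sum b_jT^j)^{p}=1+\sum b_j^pT^{jp}$.
4. If $B'$ is a finite locally free $B$-algebra of rank $\delta$, the norm $\Lambda_m(B')\to\Lambda_m(B)$ commutes with base change. On $\Lambda_m(B)$ it is the $\delta$-th power.

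**Definition 1.2.** A sequence $(M_n)_{n\geq1}$ of abelian groups or sheaves is *negligible* if one power of $p$ annihilates all $M_n$. A sequence of homomorphisms is an *isogeny* if its kernels and cokernels are negligible.

Negligible sequences are closed under subquotients and extensions. By fact 1, all assertions below about negligibility hold for $(W_n)$ if and only if they hold for $(\Lambda_m)$. We use whichever is more convenient.

### 1.3 $W\mathcal O$-rational singularities

A *finite quotient* is a normal variety which receives a finite surjective morphism from a smooth variety. A *quasi-resolution* of a variety $Y$ is a projective surjection $f:Y'\to Y$ such that $Y'$ is a finite quotient and $K(Y')/K(Y)$ is finite and purely inseparable. The "topological finite quotients" of [CR] form the same class, as one sees by composing with a power of Frobenius.

**Definition 1.3.** A normal variety $Y$ is *$W\mathcal O$-rational* if, for a quasi-resolution $f:Y'\to Y$, the sheaves $R^if_*W_n\mathcal O_{Y'}$ are negligible for all $i>0$.

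This agrees with the definition in [CR], by [PZ, Proposition 3.10].

**Theorem 1.4** (de Jong; Chatzistamatiou and Rülling [CR, Theorems 2 and 3, §4.4]). *Every variety has a quasi-resolution. Definition 1.3 does not depend on its choice. Finite quotients, and in particular smooth varieties, are $W\mathcal O$-rational.*

Let $f:Y'\to Y$ be a quasi-resolution of a $W\mathcal O$-rational variety. Since $Y$ is normal, $(f_*\mathcal O_{Y'})^{p^e}\subseteq\mathcal O_Y$ for some $e$. Fact 3 and the Leray spectral sequence show that
$$H^i_{Y_0}(Y,W_n\mathcal O)\to H^i_{f^{-1}Y_0}(Y',W_n\mathcal O)\quad\text{is an isogeny}\tag{1}$$
for every closed $Y_0\subseteq Y$, with an exponent independent of $Y_0$ and $i$.

**Lemma 1.5.** *A variety which is smooth over a $W\mathcal O$-rational variety is $W\mathcal O$-rational. A normal variety with an étale covering by $W\mathcal O$-rational varieties is $W\mathcal O$-rational.*

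*Proof.* The base change of a quasi-resolution $Y'\to Y$ along a smooth morphism of varieties is again a quasi-resolution. The functor $W_n$ preserves étale morphisms and commutes with étale base change [LZ, Appendix]. So $R^if_*W_n\mathcal O$ commutes with étale base change. This proves both claims for étale morphisms, for which see also [PZ, §3].

A smooth morphism is locally étale over an affine space. It therefore remains to treat $Y\times\mathbb A^1$ with $Y$ affine. The substitutions $T\mapsto x^aT^b$, for coprime $a\ge0$ and $1\le b\le m$, give a functorial map
$$\bigoplus_{(a,b)}\Lambda_{\lfloor m/b\rfloor}(B)\to\Lambda_m(B[x]).$$
It is bijective on the quotients of the $T$-adic filtration, hence bijective. Apply this to the Čech complex of an affine covering of $Y'$. It follows that $H^i(Y'\times\mathbb A^1,\Lambda_m\mathcal O)$ is a direct sum of groups $H^i(Y',\Lambda_{m'}\mathcal O)$. ∎

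**Lemma 1.6.** *Let $Y$ be $W\mathcal O$-rational and let $h:S\to Y$ be a projective surjection of varieties. Then one power of $p$ annihilates the kernels of*
$$H^i_{Y_0}(Y,W_n\mathcal O)\to H^i_{h^{-1}Y_0}(S,W_n\mathcal O)$$
*for all $i$, all $n$ and all closed $Y_0\subseteq Y$.*

*Proof.* Replacing $S$ by the closure of a closed point of the generic fibre, we may assume that $h$ is generically finite. By flattening [RG], there is a projective birational $Y_1\to Y$ over which the strict transform $S_1$ of $S$ is flat, and hence finite.

Let $Y_2\to Y_1$ be a quasi-resolution and put $S_2=S_1\times_{Y_1}Y_2$. Then $Y_2\to Y$ is a quasi-resolution, so (1) applies to it. The map $S_2\to Y_2$ is finite locally free, say of rank $\delta$. By fact 4, $\delta$ annihilates the kernel of pullback from $Y_2$ to $S_2$. The assertion follows because $S_2\to Y$ factors through $S$ and all the groups are $p$-power torsion. ∎

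**Lemma 1.7.** *Let $g:Z\to Y$ be a projective surjection, where $Y$ is a normal affine variety of dimension $d$ and $Z$ is $W\mathcal O$-rational. If $H^i(Z,W_n\mathcal O)$ is negligible for $0<i\le d$, then $Y$ is $W\mathcal O$-rational.*

*Proof.* Let $Y'\to Y$ be a quasi-resolution. There is exactly one point of $Z\times_YY'$ over the generic point of $Z$, and its residue field is purely inseparable over $K(Z)$. Let $Z'$ be a quasi-resolution of its closure. Then $Z'\to Z$ is a quasi-resolution, and $Z'\to Y'$ is a projective surjection.

By (1), $H^i(Z',W_n\mathcal O)$ is negligible for $0<i\le d$. By Theorem 1.4 and Lemma 1.6, so is $H^i(Y',W_n\mathcal O)$. For $i>d$ the latter group vanishes. Since $Y$ is affine, this proves the lemma. ∎

### 1.4 The Cohen–Macaulay property

For a smooth variety $S$ of dimension $d$, the shifted sheaf $W_n\omega_S[d]$ is the canonical dualizing complex of the scheme $(S,W_n\mathcal O_S)$. Its Cartier operator is the Grothendieck dual of $F$ [Ba, §2.2].

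**Theorem 1.8** (Baudin [Ba, Theorem A, in the form given in §1.3]). *Let $\pi:S\to Y$ be a proper birational morphism of varieties with $S$ smooth. There is an $e$ such that the Cartier operator is nilpotent on $p^eR^j\pi_*W_n\omega_S$ for all $j>0$ and $n\ge1$.*

For an ideal $I=(f_1,\dots,f_k)$, we write $H^i_I(W_nB)$ for local cohomology with respect to $[f_1],\dots,[f_k]$. The next statement is essentially contained in [Ba, §5.1]. We derive the uniform version that we need.

**Proposition 1.9.** *Let $Y=\operatorname{Spec}R$ be $W\mathcal O$-rational. There is an $N$ such that $p^NH^i_I(W_nR_{\rm perf})=0$ for all $n$, all proper ideals $I\subset R$ and all $i<\operatorname{height}I$.*

*Proof.* By [dJ] there is a projective, generically finite surjection $f:S\to Y$ with $S$ smooth. By Stein factorization, the conclusion of Theorem 1.8 holds for $f$.

Let $\wp\subset R$ be a prime of height $h$. By Grothendieck duality and local duality, $H^i_\wp((Rf_*W_n\mathcal O_S)_\wp)$ is the Matlis dual of $(R^{h-i}f_*W_n\omega_S)_\wp$, and $F$ is dual to the Cartier operator. Put $\mathcal K_n=\varinjlim_FRf_*W_n\mathcal O_S$. Then $p^e$ annihilates $H^i_\wp((\mathcal K_n)_\wp)$ for all $i<h$.

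Filter the supports by codimension. This gives $H^i_{V(I)}(Y,\mathcal K_n)$ a filtration with at most $\dim R+1$ steps. Each step is a subquotient of a direct sum of groups $H^i_\wp((\mathcal K_n)_\wp)$ with $\wp\supseteq I$. Hence $p^{e(\dim R+1)}$ annihilates $H^i_{V(I)}(Y,\mathcal K_n)$ for $i<\operatorname{height}I$.

Finally, pass to the direct limit over $F$ in Lemma 1.6. It shows that one power of $p$ annihilates the kernels of all the maps $H^i_I(W_nR_{\rm perf})\to H^i_{V(I)}(Y,\mathcal K_n)$. ∎

**Lemma 1.10.** *Let $B$ be a unital $\mathbb F_p$-algebra and let $I=(f_1,\dots,f_k)\subseteq B$. Suppose that $p^NH^i_I(W_nB)=0$ for all $i<k$ and all $n$. Then in $W(B)$*
$$p^{2kN}\Big(\big([f_1],\dots,[f_{k-1}]\big):[f_k]\Big)\subseteq\big([f_1],\dots,[f_{k-1}]\big).$$

*Proof.* The Koszul complex on $[f_1],\dots,[f_k]$ becomes exact when any $[f_j]$ is inverted. So there is a spectral sequence from the Koszul cohomology of the modules $H^i_I(W_nB)$ to the Koszul cohomology of $W_nB$. Hence $p^{kN}$ annihilates the latter in degrees below $k$. Equivalently, it annihilates the Koszul homology $H_j(W_nB)$ for $j>0$.

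The exact sequence
$$0\to{\varprojlim}^1H_2(W_nB)\to H_1(W(B))\to\varprojlim H_1(W_nB)$$
now shows that $p^{2kN}H_1(W(B))=0$. An element of the colon ideal is the last entry of a Koszul $1$-cycle. The last entry of a boundary lies in $([f_1],\dots,[f_{k-1}])$. ∎

## 2 Cohomology of groups with Witt vector coefficients

The aim of this section is Theorem 2.6. Let $I$ be a $G$-stable ideal of a $G$-algebra $A$. The Hochschild complex $C^r(I)=K[G^r]\otimes I$ has differential $\partial=\sum(-1)^jd^j$, and the $d^j$ are ring homomorphisms. We can therefore apply $W_n$ or $\Lambda_m$ to it term by term. We denote the resulting cohomology by $H^i(G,W_nI)$ or $H^i(G,\Lambda_mI)$.

In degree $0$ we obtain $W_n(I^G)$ and $\Lambda_m(I^G)$. By fact 2, the sequence $0\to I\to A\to A/I\to0$ gives a long exact sequence. In §§2.1 and 2.2 the group $G$ is reductive and $i>0$.

### 2.1 Annihilation of cocycles

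**Lemma 2.1.** *Let $J\subseteq I$ be $G$-stable ideals with $I^{p^e}\subseteq J$. Then the kernel and cokernel of $H^i(G,\Lambda_mJ)\to H^i(G,\Lambda_mI)$ are annihilated by $p^e$.*

*Proof.* By fact 3, the $p^e$-th power maps $\Lambda_mC^\bullet(I)$ into $\Lambda_mC^\bullet(J)$. ∎

The next lemma gives the uniformity in $m$. Its hypothesis concerns only ordinary cohomology.

**Lemma 2.2.** *Let $I^2\subseteq J\subseteq I$ be $G$-stable ideals such that $H^i(G,J)\to H^i(G,I)$ is zero. Then $p$ annihilates $H^i(G,\Lambda_mI)$ for all $m$.*

*Proof.* By Lemma 2.1 it suffices to show that every cocycle $u\in\Lambda_mC^i(J)$ is a coboundary in $\Lambda_mC^\bullet(I)$.

Suppose that $u\equiv1+aT^s \pmod{T^{s+1}}$ with $s\geq1$. Then $a\in C^i(J)$ is a cocycle, so $a=\partial b$ for some $b\in C^{i-1}(I)$. Consider the coboundary
$$v=\prod_j\big(1+d^j(b)T^s\big)^{(-1)^j}=1+aT^s+\cdots.$$
All its further coefficients lie in $C^i(I^2)\subseteq C^i(J)$. So $uv^{-1}$ is again a cocycle in $\Lambda_mC^i(J)$, and it is congruent to $1$ modulo $T^{s+1}$. After at most $m$ steps we reach $1$. ∎

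**Corollary 2.3.** (a) *If $I^G$ is nilpotent, then $H^i(G,\Lambda_mI)$ is negligible.*

(b) *If $t\in A^G$ is a nonzerodivisor and $tH^i(G,A)=0$, then $H^i(G,\Lambda_m(tA))$ is negligible.*

*Proof.* (a) The Rees algebra $B=\bigoplus_{a\ge0}I^a$ is a graded $G$-algebra. The algebra $B^G$ is finitely generated, and its homogeneous elements of positive degree are nilpotent. So $B^G$ vanishes in large degrees. By Theorem 1.1(a), the same holds for $H^i(G,B)=\bigoplus_aH^i(G,I^a)$. Choose $a\geq1$ with $H^i(G,I^a)=0$. Apply Lemma 2.2 with both ideals equal to $I^a$, and then Lemma 2.1.

(b) The inclusion $t^2A\subseteq tA$ is isomorphic to multiplication by $t$ on $A$. So Lemma 2.2 applies. ∎

### 2.2 Finite extensions

**Lemma 2.4.** *Let $A\subseteq B$ be a finite extension of $G$-algebras which are domains. Let $0\neq t\in A^G$ be such that $B_t$ is locally free over $A_t$. If $H^i(G,\Lambda_m(tB))$ is negligible, then so is $H^i(G,\Lambda_m(tA))$.*

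*Proof.* Let $\delta$ be the rank of $B_t$. Each map $d^j$ for $B_t$ is a base change of the corresponding map for $A_t$. So the norm is a map of complexes
$$\operatorname{Nm}:\Lambda_mC^\bullet(B_t)\to\Lambda_mC^\bullet(A_t).$$

Let $e_1,\dots,e_s$ generate $B$ as an $A$-module. The polynomial $\operatorname{Nm}(1+\sum x_je_j)\in A_t[x_1,\dots,x_s]$ has constant term $1$. Choose $c\geq1$ such that $t^c$ times each of its coefficients lies in $tA$.

Every element of $\Lambda_mC^r(t^cB)$ has the form $1+\sum t^cy_je_j$ with $y_j\in T\,C^r(A)[T]$. Its norm therefore lies in $\Lambda_mC^r(tA)$. Thus $\delta$ times the natural map
$$H^i(G,\Lambda_m(t^cA))\to H^i(G,\Lambda_m(tA))$$
factors through $H^i(G,\Lambda_m(t^cB))$. By Lemma 2.1, this last group is negligible and the natural map is an isogeny. The assertion follows. ∎

**Lemma 2.5.** *Let $G$ be connected. Let $A$ be a $G$-algebra which is a domain and in which every nonzero $G$-stable ideal contains a nonzero invariant. Then there is a nonzero $t\in A^G$ such that $H^i(G,\Lambda_m(stA))$ is negligible for every nonzero $s\in A^G$.*

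*Proof.* Put $R=A^G$, $L=\operatorname{Quot}R$ and $A_L=A\otimes_RL$. By hypothesis, $A_L$ has no $G$-stable ideal other than $0$ and $A_L$.

Over an algebraic closure $\bar L$, choose a point of $\operatorname{Spec}A_L$ with closed orbit. Let $H$ be the identity component of its reduced stabilizer. By Theorem 1.1(b), $H$ is reductive. The point and the group $H$ are defined over a finite extension $L'$ of $L$. Let $B'$ be the coordinate ring of the affine variety $G_{L'}/H$. It is a domain.

The orbit is closed and $H$ has finite index in the stabilizer scheme. So the orbit map gives a finite equivariant homomorphism $A_L\to B'$. Its kernel is $G$-stable, hence zero. Cohomology commutes with field extension, so Theorem 1.1(b) and (c) give
$$H^i(G,B')=H^i(H,L')=0.$$

Choose a finite-dimensional $G$-stable $K$-subspace of $B'$ which generates $B'$ over $A_L$. After multiplying it by a nonzero element of $R$, we may assume that its elements are integral over $A$. Together with $A$, it then generates a $G$-algebra $B\subseteq B'$ which is finite over $A$ and satisfies $B\otimes_RL=B'$.

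The finite $B^G$-module $H^i(G,B)$ vanishes after tensoring with $L$. So it is annihilated by a nonzero $t_1\in R$. The locus where $B$ is not locally free over $A$ is a proper closed $G$-stable subset of $\operatorname{Spec}A$. By hypothesis, a nonzero $t_2\in R$ vanishes on it.

Put $t=t_1t_2$. For nonzero $s\in R$, Corollary 2.3(b) shows that $H^i(G,\Lambda_m(stB))$ is negligible. Lemma 2.4 completes the proof. ∎

### 2.3 A characterization of reductive groups

**Theorem 2.6.** *For a linear algebraic group $G$, the following are equivalent.*

(a) *$G$ is reductive.*

(b) *$H^i(G,W_nA)$ is negligible for every $G$-algebra $A$ and every $i>0$.*

(c) *$H^1(G,W_nA)$ is negligible for every $G$-algebra $A$.*

*Proof.* (a)⇒(b). Embed $G$ in some $\operatorname{SL}_\ell$ and put $A'=(K[\operatorname{SL}_\ell]\otimes A)^G$. This is an $\operatorname{SL}_\ell$-algebra. By Theorem 1.1(b), the ring homomorphisms $K[\operatorname{SL}_\ell^r]\otimes A'\to K[G^r]\otimes A$ form a quasi-isomorphism of Hochschild complexes. By fact 2, this remains true after applying $\Lambda_m$. So we may assume that $G$ is connected.

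Fix $i>0$ and let $A\ne0$. By noetherian induction, we may assume the assertion for $A/I$ whenever $I\ne0$ is $G$-stable. By the long exact sequence, it suffices to find one nonzero $G$-stable ideal $I$ for which $H^i(G,\Lambda_mI)$ is negligible.

If some nonzero $G$-stable ideal has nilpotent invariants, Corollary 2.3(a) applies. Otherwise $A$ is reduced, and every nonzero $G$-stable ideal contains a nonzero invariant.

In this case let $\wp$ be a minimal prime, and put $\bar A=A/\wp$. Since $G$ is connected, $\wp$ is $G$-stable. Its annihilator is nonzero and $G$-stable, so it contains an invariant $s\neq0$. The projection $sA\to s\bar A$ is an isomorphism of rings with $G$-action.

If $J\subseteq\bar A$ is a nonzero $G$-stable ideal, then $sJ$ corresponds to a nonzero $G$-stable ideal of $A$. Hence $J$ contains a nonzero invariant, and Lemma 2.5 applies to $\bar A$. With $t$ as in that lemma, take for $I$ the ideal of $A$ inside $sA$ that corresponds to $st\bar A$.

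(b)⇒(c) is clear.

(c)⇒(a). Let $V$ be a $G$-module and let $0\ne v\in V^G$. Let $I$ be the kernel of the restriction map $A=K[V]\to K[Kv]=K[x]$. The fibre product $A\times_{K[x]}A$ is a $G$-algebra. Its projection to $A$ is split by the diagonal and has kernel $I$. So (c) implies that some $p^N$ annihilates all $H^1(G,\Lambda_mI)$.

Take $m=p^N$. By the long exact sequence, $(1+xT)^{p^N}=1+x^{p^N}T^{p^N}$ lifts to $\Lambda_m(A^G)$. Hence $x^{p^N}$ is the restriction of an invariant, which we may take homogeneous. Thus $G$ is geometrically reductive, and therefore reductive [NM]. ∎

## 3 The singularities of reductive quotients

In this section $G$ is reductive and $X$ is a $W\mathcal O$-rational affine $G$-variety. We put $Y=X/\!/G=\operatorname{Spec}K[X]^G$ and $d=\dim Y$. The variety $Y$ is normal. We construct a morphism $Z\to Y$ to which Lemma 1.7 applies.

### 3.1 An auxiliary quotient with finite stabilizers

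Embed $G$ in $\operatorname{SL}(E)$, where $\ell=\dim E\ge2$. Put $r=\ell+d+1$ and
$$M=\mathbb P(E^r)\times\operatorname{Fl}(E),$$
where $\operatorname{Fl}(E)$ is the variety of complete flags. Then $M$ is smooth and projective, $\dim M\ge\dim G$, and $H^*(M,\mathcal O)=K$.

Let $M^\circ\subseteq M$ be the open set where the $r$ vectors span $E$. Its complement has codimension $r-\ell+1=d+2$.

For an ample $G$-linearized line bundle $\mathcal L$ on $M$, put
$$Z=\operatorname{Proj}\bigoplus_{k\ge0}\big(K[X]\otimes H^0(M,\mathcal L^k)\big)^G.$$
Let $U\subseteq X\times M$ be the semistable set, where some invariant section of positive degree does not vanish. Then $Z$ is projective over $Y$, and $q:U\to Z$ is a good quotient. In particular $q$ is affine and surjective, and $\mathcal O_Z=(q_*\mathcal O_U)^G$.

**Proposition 3.1.** *One can choose $\mathcal L$ so that $U\supseteq X\times M^\circ$ and every fibre of $q$ is a single orbit of dimension $\dim G$.*

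*Proof.* Let $D$ be a maximal torus of $G$. Choose a basis of $E$ in which $D$ is diagonal. Only finitely many subtori of $D$ occur as the identity component of the $D$-stabilizer of a point of $X\times M$. In each nontrivial one, choose a nontrivial one-parameter subgroup. Call the resulting finite set $\mathcal S$.

Choose a weight $\chi$ of $\operatorname{GL}(E)$ such that the line bundle $\mathcal L_\chi$ on $\operatorname{Fl}(E)$ is ample and
$$\langle\chi,\tau\lambda\rangle\ne0\quad\text{for all }\lambda\in\mathcal S\text{ and all permutations }\tau\in S_\ell.$$
This excludes only finitely many hyperplanes. The scalars act on $P=H^0(\operatorname{Fl}(E),\mathcal L_\chi)$ with some weight $b$.

Choose $c$ so large that $P\otimes\det^c$ is a polynomial representation and that $a=c\ell+b$ is positive and exceeds all $|\langle\chi,\tau\lambda\rangle|$. Put $\mathcal L=\mathcal O(a)\boxtimes\mathcal L_\chi$.

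Let $([w_0],\varphi)\in M^\circ$. Choose $\ell$ indices for which the corresponding components of $w_0$ form a basis of $E$. For $w\in E^r$, let $g_w\in\operatorname{End}(E)$ be the matrix with these components of $w$ as columns. For $s\in P$, the map
$$E^r\to P,\qquad w\mapsto\det(g_w)^c\,g_w\cdot s$$
is polynomial, homogeneous of degree $a$ and $\operatorname{SL}(E)$-equivariant. So it is an invariant section of $\mathcal L$. Since $\mathcal L_\chi$ is globally generated and $g_{w_0}$ is invertible, we can choose $s$ so that this section does not vanish at $([w_0],\varphi)$. Hence $X\times M^\circ\subseteq U$.

Suppose that $\lambda\in\mathcal S$ fixes a point $u\in X\times M$. It acts on the fibre of $\mathcal L$ at $u$ with a weight of the form $a\mu\pm\langle\chi,\tau\lambda\rangle$, where $\mu\in\mathbb Z$. By the choice of $\chi$ and $a$, this weight is nonzero. So every invariant section of positive degree vanishes at $u$, and $u\notin U$.

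A closed orbit in $U$ is affine, so its stabilizers are reductive by Theorem 1.1(b). If they were infinite, one of them would contain a nontrivial subtorus of $D$. Some point of the orbit would then be fixed by an element of $\mathcal S$, which we have just excluded.

So every closed orbit in $U$ has dimension $\dim G$. An orbit which is not closed has a closed orbit of smaller dimension in its closure. Hence all orbits are closed, and they are the fibres of $q$. ∎

We fix such an $\mathcal L$. Then $Z$ is a normal variety of dimension $\dim U-\dim G$. The map $Z\to Y$ is surjective, because $U\to X$ is.

**Proposition 3.2.** *$Z$ is $W\mathcal O$-rational.*

The stabilizer schemes need not be reduced, so we cannot expect étale slices. We use instead slices which are smooth over $X$ and only quasi-finite over $Z$.

*Proof.* Let $z\in Z$ be a closed point and let $u=(x,y)\in q^{-1}(z)$. Let $\mathfrak m$ be the maximal ideal of $\mathcal O_{U,u}$, and put $g=\dim G$. Since $\dim M\ge g$, there are $h_1,\dots,h_g\in\mathfrak m$ whose restrictions to $\{x\}\times M$ are part of a regular system of parameters at $u$. This property is not affected by adding elements of $\mathfrak m^2$.

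We modify the $h_j$ successively so that they restrict to a system of parameters of the $g$-dimensional fibre $q^{-1}(z)$ at $u$. At step $j$, the minimal primes of $q^{-1}(z)\cap\{h_1=\dots=h_{j-1}=0\}$ at $u$ have positive dimension. So they do not contain $\mathfrak m^2$. By prime avoidance for cosets, some element of $h_j+\mathfrak m^2$ lies in none of them.

Let $\Sigma$ be the zero scheme of $h_1,\dots,h_g$ in a small neighbourhood of $u$. By the Jacobian criterion, $\Sigma$ is smooth over $X$, and $\dim\Sigma=\dim U-g=\dim Z$. The map $\Sigma\to Z$ is quasi-finite at $u$.

By étale localization [EGA, 18.12.1], there are a connected affine étale neighbourhood $Z_1$ of $z$ and a nonempty connected open $\Sigma_1\subseteq\Sigma\times_ZZ_1$ which is finite over $Z_1$. Both $\Sigma_1$ and $Z_1$ are normal varieties of dimension $\dim Z$. So $\Sigma_1\to Z_1$ is surjective.

The variety $\Sigma_1$ is smooth over $X$, hence $W\mathcal O$-rational by Lemma 1.5. It is affine, so $H^i(\Sigma_1,W_n\mathcal O)=0$ for $i>0$. By Lemma 1.7, $Z_1$ is $W\mathcal O$-rational. Since $z$ was arbitrary, Lemma 1.5 gives the assertion. ∎

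**Proposition 3.3.** *$H^i(Z,W_n\mathcal O)$ is negligible for $0<i\le d$.*

*Proof.* For a $G$-variety $S$, let $H^i_G(S,W_n\mathcal O)$ be the cohomology of $W_n\mathcal O$ on the simplicial scheme $(G^j\times S)_{j\ge0}$. It is the abutment of a spectral sequence with terms $H^k(G^j\times S,W_n\mathcal O)$. For affine $S$ it equals $H^i(G,W_nK[S])$. Consider the pullback maps
$$H^i(G,W_nK[X])\xrightarrow{\ \alpha\ }H^i_G(X\times M,W_n\mathcal O)\xrightarrow{\ \beta\ }H^i_G(U,W_n\mathcal O)\xleftarrow{\ \gamma\ }H^i(Z,W_n\mathcal O).$$

*The map $\alpha$ is bijective.* Since $H^*(M,\mathcal O)=K$, the projections $G^j\times X\times M\to G^j\times X$ induce isomorphisms on the cohomology of $\mathcal O$. By fact 2, they do so for $W_n\mathcal O$.

*The map $\beta$ is bijective for $i\le d$.* The scheme $G^j\times X\times M$ is flat over the smooth variety $M$. Every point outside $G^j\times U$ lies over $M\setminus M^\circ$, so its local ring has depth at least $d+2$. The cohomology of $\mathcal O$ with support in these points therefore vanishes in degrees at most $d+1$. By fact 2 the same holds for $W_n\mathcal O$. The spectral sequence with supports gives the claim.

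*The map $\gamma$ is an isogeny.* Cover $Z$ by finitely many affine open sets, and denote their intersections by $Z_J$. Each $q^{-1}Z_J$ is affine, with invariant ring $K[Z_J]$. The Čech spectral sequence for $H^*_G(U,W_n\mathcal O)$ has terms $H^k(G,W_nK[q^{-1}Z_J])$. Its row $k=0$ is the Čech complex of $W_n\mathcal O_Z$. Each row with $k>0$ is negligible by Theorem 2.6.

Finally, $H^i(G,W_nK[X])$ is negligible for $i>0$, again by Theorem 2.6. ∎

### 3.2 The main theorem

**Main Theorem 3.4.** *Let $G$ be reductive, and let $X$ be an affine $G$-variety with $W\mathcal O$-rational singularities, for example a smooth one. Put $R=K[X]^G$. Then $\operatorname{Spec}R$ has $W\mathcal O$-rational singularities. Moreover, there is an $N$ with the following properties.*

(a) *We have $p^NH^i_I(W_nR_{\rm perf})=0$ for all $n$, all proper ideals $I\subset R$ and all $i<\operatorname{height}I$.*

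(b) *If $f_1,\dots,f_k\in R$ generate a proper ideal of height $k$, then in $W(R_{\rm perf})$*
$$p^N\Big(\big([f_1],\dots,[f_{k-1}]\big):[f_k]\Big)\subseteq\big([f_1],\dots,[f_{k-1}]\big).$$

*In particular, for every $G$-module $V$, the Teichmüller lifts of any homogeneous system of parameters of $R=K[V]^G$ form a regular sequence in $W(R_{\rm perf})[1/p]$.*

*Proof.* By Propositions 3.2 and 3.3, the projective surjection $Z\to\operatorname{Spec}R$ satisfies the hypotheses of Lemma 1.7. Hence $\operatorname{Spec}R$ is $W\mathcal O$-rational. Proposition 1.9 gives (a). After enlarging $N$, Lemma 1.10 gives (b), since $k\le\dim R$.

For the last statement, $K[V]^G$ is a graded affine domain. So the first $k$ members of a homogeneous system of parameters generate an ideal of height $k$, and (b) applies for each $k$. The lifts generate a proper ideal, because evaluation at $0\in V$ gives a homomorphism to $W(K)[1/p]$ which sends them to zero. ∎

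## 4 Applications of the main theorem

### 4.1 The sequences of Kemper and Kohls

The lower bound for the Cohen–Macaulay defect in [Ko, Hauptsatz 3.6] uses invariants $a_1,\dots,a_k$ which form a partial system of parameters of the polynomial ring $K[V]$. If they annihilate a nonzero class in $H^1(G,K[V])$, the ideal they generate in $K[V]^G$ has depth $2$, however large $k$ is. For sequences of this kind we need neither the perfection nor Theorem 1.8.

**Corollary 4.1.** *Let $G$ be reductive, and let $a_1,\dots,a_k\in K[V]^G$ be a partial homogeneous system of parameters of $K[V]$. Then $[a_1],\dots,[a_k]$ is a regular sequence in $W(K[V]^G)[1/p]$.*

*Proof.* Put $I=(a_1,\dots,a_k)$. The $a_j$ form a regular sequence in each $C^r(K[V])$. By fact 2, $H^j_I(W_nC^r(K[V]))=0$ for $j<k$. So the double complex formed from $W_nC^\bullet(K[V])$ and the Čech complex of the $[a_j]$ has no cohomology in degrees below $k$.

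Its other spectral sequence has terms $H^j_I(H^i(G,W_nK[V]))$. These are negligible for $i>0$ by Theorem 2.6. Hence $H^j_I(W_n(K[V]^G))$ is negligible for $j<k$. Apply this and Lemma 1.10 to each initial segment of the sequence. The lifts generate a proper ideal as before. ∎

**Example 4.2.** Let $\langle X,Y\rangle$ be the natural $\operatorname{SL}_2$-module and let
$$V=\langle X^p,Y^p\rangle\oplus\langle X,Y\rangle^{\oplus k}.$$
By [Ko, §4.6], the Cohen–Macaulay defect is at least $k-3$ for $K[V]^{\operatorname{SL}_2}$ and at least $k-2$ for $K[V]^{\mathbb G_a}$. The conclusions of the main theorem hold for both rings. For the second we use Roberts' isomorphism $K[V]^{\mathbb G_a}\cong K[V\oplus\langle X,Y\rangle]^{\operatorname{SL}_2}$ [Ko, §1.4.2]. The same argument covers every $\mathbb G_a$-module which extends to $\operatorname{SL}_2$.

### 4.2 Projective quotients and rational points

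**Corollary 4.3.** *Let a reductive group $G$ act on a smooth projective variety $X$, with an ample linearization such that $X^{ss}\ne\emptyset$. Put $Q=X^{ss}/\!/G$.*

(a) *$Q$ is $W\mathcal O$-rational. If $H^i(X,W_n\mathcal O)$ is negligible, then so is $H^i(Q,W_n\mathcal O)$.*

(b) *Suppose that $K=\overline{\mathbb F}_p$ and that $H^i(X,W_n\mathcal O)$ is negligible for all $i>0$, as it is for $X=\mathbb P(V)$. Then every model $Q_0$ of $Q$ over a finite field $\mathbb F_q$ satisfies*
$$|Q_0(\mathbb F_q)|\equiv1\pmod q.$$

*Proof.* (a) The variety $Q$ is covered by quotients of smooth affine $G$-varieties, so the main theorem applies. Let $X'$ be a quasi-resolution of the closure of the graph of $X^{ss}\to Q$. Then $X'\to X$ is a quasi-resolution and $X'\to Q$ is a projective surjection. Now use (1) and Lemma 1.6.

(b) By (a) and faithfully flat base change, $H^i(Q_0,W\mathcal O)\otimes\mathbb Q=0$ for $i>0$. By [BBE, §1], $|Q_0(\mathbb F_q)|$ is congruent modulo $q$ to the alternating sum of the traces of the $q$-Frobenius on these spaces for $i\geq0$. The term for $i=0$ is $1$. ∎

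For instance, part (a) applies in every characteristic to the GIT moduli spaces of hypersurfaces and of binary forms.

### 4.3 Remarks on the limits of the theorem

**Remark 4.4.** The perfection $R_{\rm perf}$ alone need not be Cohen–Macaulay. Let a generator $\sigma$ of $\mathbb Z/p$ act on $K[X_1,Y_1,X_2,Y_2,X_3,Y_3]$ by fixing the $X_i$ and sending $Y_i$ to $Y_i+X_i$. Let $R$ be the invariant ring. We follow the argument of [Ko, Lemma 3.2].

The invariant $m=X_1Y_2-X_2Y_1$ satisfies $mX_3\in(X_1,X_2)R$. Suppose that $m^q=c_1X_1^q+c_2X_2^q$ with $c_1,c_2\in R$ and $q$ a power of $p$. Then $Y_2^q-c_1=hX_2^q$ for a polynomial $h$, and $\sigma h-h=1$. This is impossible at the origin. Hence $X_1,X_2,X_3$ is not a regular sequence in $R_{\rm perf}$.

**Remark 4.5.** The conclusion of the main theorem is not a general property of normal graded domains. If $R$ is a normal cone over an ordinary abelian surface, then $H^2_{R_+}(W_nR_{\rm perf})$ contains an element of order $p^n$. Bhatt [Bh] used classes of this kind to obstruct the existence of finite Cohen–Macaulay extensions.

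**Remark 4.6.** The main theorem gives no lower bound for the depth of $R$ itself, and our proof gives no explicit value of $N$. We also do not know whether $R_{\rm perf}$ is Cohen–Macaulay when $X$ is smooth and the stabilizers of all closed orbits have component groups of order prime to $p$.
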